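\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage[round]{natbib}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Sch}{\mathscr{S}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\title{Hardy's uncertainty principle for Schr\"odinger evolutions\\ with a bounded potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the dynamical Hardy uncertainty principle of Escauriaza, Kenig, Ponce, and Vega does not extend to all bounded potentials. In every dimension there is a real, smooth, bounded potential for which a non-zero solution of the Schr\"odinger equation is compactly supported at two different times. We also determine, up to an absolute constant, how large such a potential has to be. For $H^k$ solutions on $[0,T]$, the principle holds with its sharp Gaussian constant if the size of the potential at spatial infinity is below $\pi\sqrt{2k-1}/T$, and it can fail when that size is at most $140\sqrt{k}/T$. In particular, it holds for $H^\infty$ solutions and every bounded complex potential. The counterexample uses a lens transform of the same form as the time-space transformation that links an Ornstein--Uhlenbeck bridge to a Brownian motion.
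\end{abstract}

\section{Introduction}\label{sec:intro}

The theorem of \cite{Hardy} says that a function and its Fourier transform cannot both decay faster than a pair of dual Gaussians. It can be read as a uniqueness statement for the free Schr\"odinger equation: a solution that decays like $e^{-|x|^2/\alpha^2}$ at time $0$ and like $e^{-|x|^2/\beta^2}$ at time $T$ is zero if $\alpha\beta<4T$. In this form the statement makes sense for $i\partial_tu+\Delta u=V(x,t)u$, and one may ask which potentials preserve it.

Uniqueness from information at two times was obtained by \cite{KPV} and \cite{IK} under conditions on the support, and by \cite{EKPV06} under super-Gaussian decay. \cite{EKPV08} reached Gaussian decay with $\alpha\beta<2T$, and \cite{EKPV10} obtained the sharp range $\alpha\beta<4T$. Magnetic fields were added by \cite{BFGRV} and \cite{CF}, and the subject is surveyed in \cite{EKPV12} and \cite{FBM}. The sharp theorem asks $V$ to be bounded and, in addition, to satisfy one of two conditions. Either $V$ is a real time-independent potential plus a term with Gaussian decay, or
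\begin{align}\label{eq:EKPV}
\lim_{R\to\infty}\int_0^T\|V(\cdot,t)\|_{L^\infty(|x|>R)}\,\rmd t=0.
\end{align}

The additional condition serves to show that the decay at times $0$ and $T$ is inherited by the intermediate times. The convexity estimates that follow involve only $\|V\|_\infty$. Moreover, boundedness alone is enough in the analogous theorems for the heat equation \citep{EKPV16} and for the discrete Schr\"odinger equation \citep{FBV,JLMP}. This leaves the question of whether it is also enough for the Schr\"odinger equation on $\R^n$. We know of no earlier answer, even for solutions that are compactly supported at both times.

We answer this question in the negative, in every dimension and with a real smooth potential (Theorem \ref{th:counter}). We then show what can replace \eqref{eq:EKPV}. If $M_\infty$ is the size of $V$ at spatial infinity, the sharp principle holds for $H^k$ solutions whenever $TM_\infty<\pi\sqrt{2k-1}$ (Theorem \ref{th:hardy}). Our counterexamples lie in $H^k$ and have $TM_\infty\leq140\sqrt k$, so the order $\sqrt k$ is exact.

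Our change of variables has a counterpart in optimal stopping. Following \cite{Shepp}, \cite{ADG} handle a process pinned at a terminal time by changing time and dividing space by the geometric mean of two affine functions. For the Schr\"odinger equation this change belongs to the family of lens transforms \citep{Niederer}. Its use here is that it freezes, simultaneously, the phases of two waves that focus at different times. In the new variables a bounded potential can move the whole tail of a solution from one wave to the other, as in a Rabi oscillation. Repeating the step brings an expanding tail to rest, and time reversal sends it back. Building a counterexample by passing from one mode to the next is a classical device in unique continuation; see \cite{Meshkov}.

Section \ref{sec:formulation} states the problem and fixes notation, and Section \ref{sec:reformulation} gives the change of variables. The transfer between two waves is carried out in Section \ref{sec:transfer}, and Section \ref{sec:original} assembles the counterexample. Section \ref{sec:uniqueness} proves the matching uniqueness theorem. Section \ref{sec:conclusions} closes with what remains open.

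\section{Formulation of the problem}\label{sec:formulation}

Let $n\geq1$, $T>0$, and $V\in L^\infty(\R^n\times[0,T];\mathbb{C})$. By a solution of
\begin{align}\label{eq:S}
i\partial_tu+\Delta u=Vu
\end{align}
we mean a distributional solution in $C([0,T];L^2(\R^n))$. By Duhamel's formula and Gronwall's inequality, a solution that vanishes at one time vanishes at all times. We write $\|\cdot\|$ for the norm of $L^2(\R^n)$ and $\jp{x}:=(1+|x|^2)^{1/2}$. The problem is to decide whether
\begin{align}\label{eq:H}
\big\|e^{|x|^2/\alpha^2}u(0)\big\|+\big\|e^{|x|^2/\beta^2}u(T)\big\|<\infty,\qquad \alpha,\beta>0,\quad\alpha\beta<4T,
\end{align}
forces $u\equiv0$. The answer will depend on
\begin{align*}
M_\infty(V):=\lim_{R\to\infty}\|V\|_{L^\infty(\{|x|>R\}\times[0,T])}.
\end{align*}
We use the same notation on other time intervals. The product $TM_\infty(V)$ is invariant under the scaling $(x,t)\mapsto(\lambda x,\lambda^2t)$.

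Let $\Sigma^m$ be the Hilbert space of functions with $x^\nu\partial^{\nu'}f\in L^2$ for $|\nu|+|\nu'|\leq m$. The Schwartz space is $\Sch=\bigcap_m\Sigma^m$. We call a potential \emph{tame} if it is real, smooth, radial in $x$, and satisfies $|\partial_t^l\partial_x^\nu V|\leq C_{l,\nu}\jp{x}^{2l+|\nu|}$ for all $l$ and $\nu$. Tame potentials are bounded.

\begin{lemma}\label{lm:tame}
Let $V$ be tame on a compact interval $I$. Data in $\Sigma^m$ give solutions of \eqref{eq:S} in $C(I;\Sigma^m)$, and the propagator is an isomorphism of $\Sch$ that commutes with rotations. With data in $\Sch$ and a source term in $C^\infty(I;\Sch)$, the solution belongs to $C^\infty(I;\Sch)$.
\end{lemma}

\begin{proof}
Since $xe^{it\Delta}=e^{it\Delta}(x-2it\nabla)$, the free group is strongly continuous on $\Sigma^m$. By Leibniz's rule, multiplication by $V(t)$ is uniformly bounded and strongly continuous on $\Sigma^m$. Duhamel's equation can therefore be solved by iteration in each $\Sigma^m$, in both directions of time. Time derivatives are obtained from the equation, and the statement on rotations follows from uniqueness.
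\end{proof}

From now on we fix an integer $k\geq1$ and set
\begin{align*}
\kappa:=k+\tfrac14,\qquad p:=\kappa+\tfrac n2.
\end{align*}
For a smooth function $F$ of $x$, and possibly of time, we write $F\sim\sum_{m\geq0}F_m$ if the following holds. For every space-time derivative $\partial$, of order zero or more, and every $d>0$, we have $\partial(F-\sum_{m<m'}F_m)=O(|x|^{-d})$ as $|x|\to\infty$, uniformly in time, for all sufficiently large $m'$. Thus $F\sim0$ means that $F$ is a smooth function of time with values in $\Sch$. For $b\in\R$, let $\cC_b$ be the class of smooth radial functions such that
\begin{align}\label{eq:class}
f\sim e^{ib|x|^2/4}\sum_{m\geq0}c_m|x|^{-p-2m},\qquad c_m\in\mathbb{C},\quad c_0\neq0.
\end{align}
The tail of such a function moves with velocity $bx$, so we call $b$ its \emph{rate}.

\section{Reformulation of the problem}\label{sec:reformulation}

For smooth $b=b(t)$ and $a=a(x,t)$, direct differentiation gives
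\begin{align}\label{eq:chirp}
(i\partial_t+\Delta)\big(e^{ib|x|^2/4}a\big)=e^{ib|x|^2/4}\Big(-\tfrac14(b'+b^2)|x|^2a+i\partial_ta+ib\big(x\cdot\nabla+\tfrac n2\big)a+\Delta a\Big).
\end{align}
The rates of free waves thus solve $b'+b^2=0$, which means that they are logarithmic derivatives of affine functions. The next proposition turns any two of them into the constants $\pm1$. The scale in its part (ii) has the form used by \cite{ADG} for the Ornstein--Uhlenbeck bridge, while part (i) corresponds to the Brownian bridge.

\begin{proposition}[Change of time and space]\label{pr:change}\ \\
Let $\ell$ be smooth and positive on a compact interval, let $s'(t)=\ell(t)^{-2}$ and $y=x/\ell(t)$, and put
\begin{align}\label{eq:change}
u(x,t)=\ell^{-n/2}e^{i\ell'|x|^2/(4\ell)}v(y,s),\qquad V(x,t)=\ell^{-2}W(y,s).
\end{align}
Then
\begin{align}\label{eq:conj}
(i\partial_t+\Delta_x-V)u=\ell^{-n/2-2}e^{i\ell'|x|^2/(4\ell)}\big(i\partial_s+\Delta_y-\tfrac14\ell^3\ell''|y|^2-W\big)v.
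\end{align}
In particular:
\begin{itemize}
\item[(i)] If $\ell$ is affine, then $u$ solves \eqref{eq:S} if and only if $i\partial_sv+\Delta v=Wv$. Moreover, $s(t)-s(t')=(t-t')/(\ell(t)\ell(t'))$.
\item[(ii)] Let $\ell_\pm$ be positive affine functions whose rates $b_\pm:=\ell_\pm'/\ell_\pm$ satisfy $b_+>b_-$. Take $\ell:=\sqrt{2\ell_+\ell_-/D}$, where $D$ is the positive constant $\ell_+'\ell_--\ell_+\ell_-'$. Then $\ell^{-2}=(b_+-b_-)/2$, and $u$ solves \eqref{eq:S} if and only if
\begin{align}\label{eq:osc}
i\partial_sv+\Delta v+\tfrac14|y|^2v=Wv.
\end{align}
Also, $u(t)\in\cC_{b_\pm(t)}$ if and only if $v(s)\in\cC_{\pm1}$.
\end{itemize}
\end{proposition}

\begin{proof}
Identity \eqref{eq:conj} is \eqref{eq:chirp} with $b=\ell'/\ell$ and $a=\ell^{-n/2}v(x/\ell,s)$, and (i) follows at once. In (ii) we have $\ell^{-2}=(b_+-b_-)/2$ and $\ell'/\ell=(b_++b_-)/2$. Since $b_\pm'=-b_\pm^2$,
\begin{align*}
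\ell''/\ell=-\tfrac12(b_+^2+b_-^2)+\tfrac14(b_++b_-)^2=-\ell^{-4},
\end{align*}
which gives \eqref{eq:osc}. The last claim holds because $\ell'/\ell\pm\ell^{-2}=b_\pm$.
\end{proof}

Changing the rate of a tail is therefore the same as steering \eqref{eq:osc} from $\cC_1$ to $\cC_{-1}$ with a real bounded potential.

\section{Solution of the reformulated problem: transfer between two waves}\label{sec:transfer}

On the interval $0\leq s\leq L$ we look for formal series
\begin{align}\label{eq:ansatz}
v=\sum_{m\geq0}|y|^{-p-2m}\sum_{j\text{ odd}}c_{j,m}(s)e^{ij|y|^2/4},\qquad
W=\sum_{m\geq0}|y|^{-2m}\,2\Re\big(w_m(s)e^{-i|y|^2/2}\big),
\end{align}
with $c_{j,m}=0$ for $|j|>2m+1$. Set $\kappa_m:=\kappa+2m$, $d_m:=(p+2m)(p+2m+2-n)$, and $c_{j,-1}:=0$. By \eqref{eq:chirp}, these series solve \eqref{eq:osc} term by term if, for all odd $j$ and all $m\geq0$,
\begin{align}\label{eq:rec}
\frac{1-j^2}{4}c_{j,m+1}+i\big(c_{j,m}'-j\kappa_mc_{j,m}\big)+d_{m-1}c_{j,m-1}=\sum_{l=0}^m\big(w_lc_{j+2,m-l}+\overline{w_l}\,c_{j-2,m-l}\big).
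\end{align}
The terms of order $|y|^{2-p}$ vanish because $(1-j^2)c_{j,0}=0$.

\begin{proposition}[Transfer to all orders]\label{pr:formal}\ \\
Let $L>0$ and let $(c_m)_{m\geq0}$ be complex numbers with $c_0\neq0$. There are an initial subinterval $J_0$ and a terminal subinterval $J_1$ of $[0,L]$, both of positive length, and smooth solutions of \eqref{eq:rec} such that:
\begin{itemize}
\item[(i)] on $J_0$, $w_m=0$ and $c_{j,m}=0$ for $j\neq1$, and $c_{1,m}(0)=c_m$;
\item[(ii)] on $J_1$, $w_m=0$ and $c_{j,m}=0$ for $j\neq-1$, and $c_{-1,0}$ does not vanish;
\item[(iii)] $|w_0|\leq\kappa+2/L$ on $[0,L]$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose a smooth function $\gamma$ with $0\leq\gamma'\leq2/L$ that equals $0$ on an initial interval $J_0$ and $\pi/2$ on a terminal interval $J_1$. Let $A$ solve $A'=\kappa\cos(2\gamma)A$ with $A(0)=c_0$, and put
\begin{align*}
c_{1,0}:=A\cos\gamma,\qquad c_{-1,0}:=A\sin\gamma,\qquad w_0:=i(\gamma'+\kappa\sin2\gamma).
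\end{align*}
These functions satisfy
\begin{align*}
i(c_{1,0}'-\kappa c_{1,0})=\overline{w_0}\,c_{-1,0},\qquad i(c_{-1,0}'+\kappa c_{-1,0})=w_0c_{1,0},
\end{align*}
which is \eqref{eq:rec} for $m=0$ and $j=\pm1$. They also satisfy (i)--(iii).

Let $m\geq1$ and suppose that all coefficients with index below $m$ have been found. For $|j|\geq3$, equation \eqref{eq:rec} with index $m-1$ defines $c_{j,m}$. This function is zero if $|j|>2m+1$. It also vanishes on $J_0\cup J_1$, since every term in its definition does.

It remains to find $X=c_{1,m}$, $Y=c_{-1,m}$, and $w_m$. As $c_{\pm3,0}=0$, the equations for $j=\pm1$ read
\begin{align}
i(X'-\kappa_mX)&=\overline{w_0}\,Y+\overline{w_m}\,A\sin\gamma+F_+,\label{eq:X}\\
i(Y'+\kappa_mY)&=w_0X+w_mA\cos\gamma+F_-.\label{eq:Y}
\end{align}
Here $F_\pm$ is already known. It is the sum of $-d_{m-1}c_{\pm1,m-1}$ and of terms with a factor $w_l$ or $\overline{w_l}$, $l<m$. Hence $F_-=0$ on $J_0$ and $F_+=0$ on $J_1$.

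Let $(X^0,Y^0)$ solve this system with $w_m=0$ and initial value $(c_m,0)$. Then $Y^0=0$ on $J_0$. Fix $s_*$ with $\gamma(s_*)=\pi/4$, take a smooth $\zeta$ equal to $1$ on $[0,s_*]$ and to $0$ on $J_1$, and set $X:=\zeta X^0$. On the interval $\{\gamma>0\}$ we have $A\sin\gamma\neq0$, so \eqref{eq:X} expresses $w_m$ as an affine function of $\overline Y$ with smooth coefficients. Substitution in \eqref{eq:Y} gives a linear differential system for $(\Re Y,\Im Y)$, which we solve on $\{\gamma>0\}$ with $Y(s_*)=Y^0(s_*)$. By uniqueness, $Y=Y^0$ and $w_m=0$ on $\{\gamma>0\}\cap[0,s_*]$. These two formulas extend $Y$ and $w_m$ smoothly to $[0,L]$, and (i) holds. On $J_1$ we have $X=w_0=F_+=0$, so \eqref{eq:X} gives $w_m=0$. This proves (ii).
\end{proof}

The classes $\cC_b$ are stable under the addition of radial Schwartz functions, so a formal solution is enough to produce an exact one.

\begin{proposition}[Exact change of rate]\label{pr:switch}\ \\
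Let $b_\pm$ be as in Proposition \ref{pr:change}(ii) on $I=[t_0,t_1]$, and set $L:=\frac12\int_I(b_+-b_-)\,\rmd t$. For every $f\in\cC_{b_+(t_0)}$ there is a tame potential $V$, vanishing for $t$ near $t_0$ and $t_1$, with
\begin{align}\label{eq:cost}
M_\infty(V)\leq(\kappa+2/L)\max_I(b_+-b_-),
\end{align}
such that the solution of \eqref{eq:S} with $u(t_0)=f$ is smooth, radial, and satisfies
\begin{align}\label{eq:terminal}
u\sim e^{ib_-(t)|x|^2/4}\sum_{m\geq0}a_m(t)|x|^{-p-2m},\qquad a_0(t)\neq0,
\end{align}
on a terminal subinterval of $I$. In particular, $u(t_1)\in\cC_{b_-(t_1)}$.
\end{proposition}

\begin{proof}
Under \eqref{eq:change} with $s(t_0)=0$, the interval $I$ becomes $[0,L]$ and $f$ becomes some $v_0\in\cC_1$. Apply Proposition \ref{pr:formal} to the coefficients of $v_0$. We sum both series in \eqref{eq:ansatz} by Borel's method.

Let $\eta$ be smooth and real, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Multiply the $m$-th term of each series by $\eta(|y|/R_m)$, where $R_m\geq1$. The derivatives of order $d$ of this product are supported in $|y|\geq R_m$ and bounded by $C_{m,d}|y|^{-q-2m+d}$. Here $q=p$ for the first series, $q=0$ for the second, and $C_{m,d}$ does not depend on $R_m$. Choose $R_m\uparrow\infty$ with $R_m\geq2^m\max_{d\leq m}C_{m,d}$. For $d\leq m$ the bound is then at most $2^{-m}|y|^{-q-2m+d+1}$. Consequently, the sums $\widetilde v$ and $W$ are smooth, and for every $m'\geq0$ the derivatives of order $d$ of their tails $\sum_{m\geq m'}$ are $O(|y|^{-q-2m'+d})$.

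Thus $\widetilde v$ and $W$ have the expansions \eqref{eq:ansatz}, and \eqref{eq:rec} gives
\begin{align*}
\big(i\partial_s+\Delta+\tfrac14|y|^2-W\big)\widetilde v\sim0,\qquad\widetilde v(0)-v_0\in\Sch.
\end{align*}
The function $W$ is real and radial, vanishes for $s\in J_0\cup J_1$, and satisfies $|W|\leq2|w_0|+O(|y|^{-2})$.

Define $\widetilde u$ and $V$ from $\widetilde v$ and $W$ by \eqref{eq:change}. The derivative bounds show that $V$ is tame, and \eqref{eq:cost} follows from $\ell^{-2}=(b_+-b_-)/2$. By \eqref{eq:conj}, $u-\widetilde u$ solves \eqref{eq:S} with data in $\Sch$ and a source in $C^\infty(I;\Sch)$. Lemma \ref{lm:tame} gives $u-\widetilde u\sim0$, and \eqref{eq:terminal} follows from Proposition \ref{pr:formal}(ii).
\end{proof}

\section{Solution of the original problem}\label{sec:original}

We will steer a compactly supported function to a real one and then reverse time. First we need compactly supported data whose free evolution enters one of the classes \eqref{eq:class}.

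\begin{proposition}[Emission of a tail]\label{pr:emission}\ \\
Let $\chi\in C_c^\infty(\R^n)$ be radial and equal to $1$ near the origin, and let $f_0:=\chi|x|^{p-n}$. Then $f_0\in\Sigma^k$ and $e^{it\Delta}f_0\in\cC_{1/t}$ for all $t>0$.
\end{proposition}

\begin{proof}
The exponent $p-n+2m$ exceeds $-n$ and is not an integer. Hence, away from the origin, the Fourier transform of $|x|^{p-n+2m}$ is a non-zero multiple of $|\xi|^{-p-2m}$. The transform of the smooth symbol $(1-\chi)|x|^{p-n+2m}$ decreases rapidly at infinity, along with all its derivatives. Therefore the transform of $|x|^{2m}f_0$ is $\sim C_m|\xi|^{-p-2m}$ with $C_m\neq0$. Since $p>k+n/2$ and $f_0$ has compact support, $f_0\in\Sigma^k$.

Next we use the formula
\begin{align*}
e^{it\Delta}f_0(x)=(4\pi it)^{-n/2}e^{i|x|^2/(4t)}\int e^{-ix\cdot z/(2t)}e^{i|z|^2/(4t)}f_0(z)\,\rmd z
\end{align*}
and expand $e^{i|z|^2/(4t)}$ in powers of $|z|^2$. The successive terms give the series \eqref{eq:class}. For any $d$, the remainder times $f_0$ belongs to $C_c^d$ once enough terms are taken. Its transform and all the derivatives of that transform are then $O(|\xi|^{-d})$.
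\end{proof}

A solution whose rate is $0$ can be brought to rest, provided that it has no zeros. We do this by changing the clock of its modulus and reading off the potential, as in the fast-forward method of \cite{MN}.

\begin{proposition}[Bringing a solution to rest]\label{pr:rest}\ \\
Let $u$ be a smooth radial solution of the free equation on $[t_*,t_*+\varepsilon]$. Suppose that $u$ has no zeros and that $u\sim\sum_ma_m(t)|x|^{-p-2m}$, where $a_0$ is a positive constant. Then there are a smooth real potential $\widehat V=O(\jp{x}^{-2})$ and a solution $\widehat u\in C([t_*,\infty);\Sigma^k)$ for that potential with the following properties. For $t$ near $t_*$, $\widehat V=0$ and $\widehat u=u$. For $t\geq t_*+\varepsilon$, both are independent of $t$ and $\widehat u>0$.
\end{proposition}

\begin{proof}
Write $u=Re^{i\Phi}$ with $R>0$ and $\Phi$ smooth and radial, choosing the branch for which $\Phi\to0$ at infinity. The expansion of $u$ gives $R=a_0|x|^{-p}(1+O(|x|^{-2}))$, $\partial_x^\nu R=O(|x|^{-p-|\nu|})$, and $\partial_x^\nu\Phi=O(|x|^{-2-|\nu|})$. The free equation is equivalent to
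\begin{align*}
\partial_tR+2\nabla\Phi\cdot\nabla R+R\Delta\Phi=0,\qquad\partial_t\Phi+|\nabla\Phi|^2=\Delta R/R.
\end{align*}
Take a smooth $\tau$ with $0\leq\tau'\leq1$, $\tau(t)=t$ near $t_*$, and $\tau'=0$ on $[t_*+\varepsilon,\infty)$. Set
\begin{align*}
\widehat u(x,t):=R(x,\tau(t))\exp\big(i\tau'(t)\Phi(x,\tau(t))\big).
\end{align*}
The two equations above give $(i\partial_t+\Delta)\widehat u=\widehat V\widehat u$ with
\begin{align*}
\widehat V(x,t)=-\tau''(t)\,\Phi(x,\tau(t))+\big(1-\tau'(t)^2\big)\frac{\Delta R}{R}(x,\tau(t)).
\end{align*}
All the claims follow from these formulas and the bounds on $R$ and $\Phi$.
\end{proof}

A single change of rate would already give a counterexample, with a potential of size $O(k)$. Dividing it into about $\sqrt k$ small changes gives the optimal order.

\begin{theorem}\label{th:counter}
Let $n,k\geq1$ and $T>0$. There exist a real, smooth, bounded potential $V$ on $\R^n\times[0,T]$ with
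\begin{align*}
TM_\infty(V)\leq140\sqrt k,
\end{align*}
and a non-zero solution $u\in C([0,T];\Sigma^k)$ of \eqref{eq:S}, such that $u(0)$ and $u(T)$ are compactly supported. In particular, the norms in \eqref{eq:H} are finite for all $\alpha,\beta>0$.
\end{theorem}

\begin{proof}
By scaling we may take $T=2$. Let $K:=\lceil\sqrt k\rceil$ and, for $0\leq j\leq K$, set
\begin{align*}
\ell_j(t):=\frac jK+\Big(1-\frac jK\Big)t,\qquad b_j:=\ell_j'/\ell_j.
\end{align*}
Then $b_0=1/t$ and $b_K=0$. On $[1/2,1]$ we have
\begin{align*}
\frac1K\leq b_j-b_{j+1}=\frac{1}{K\ell_j\ell_{j+1}}\leq\frac4K.
\end{align*}

Start from $u(0)=f_0$ and take $V=0$ on $[0,1/2]$. Proposition \ref{pr:emission} gives $u(1/2)\in\cC_{b_0(1/2)}$. Divide $[1/2,1]$ into $K$ equal intervals and apply Proposition \ref{pr:switch} on each in turn, passing from $b_j$ to $b_{j+1}$. In every step $L\geq1/(4K^2)$. We obtain a tame potential on $[0,1]$ with
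\begin{align}\label{eq:total}
M_\infty(V)\leq\frac4K(\kappa+8K^2)\leq5\sqrt k+64\sqrt k.
\end{align}
On some interval $[t_*,1]$ with $t_*<1$ we have $V=0$ and $u\sim\sum_ma_m(t)|x|^{-p-2m}$. The leading term of the free equation gives $a_0'=0$. After multiplying $u$ by a constant, we may assume that $a_0>0$.

We now remove the zeros of $u(t_*)$. Fix $R_0$ such that $|u(x,t_*)|\geq a_0|x|^{-p}/2$ for $|x|\geq R_0$. Let $U$ be the propagator from time $0$ to time $t_*$. By Lemma \ref{lm:tame}, $U^{-1}e^{-|x|^2}$ is a radial Schwartz function. Cutting it off far from the origin, we get a radial $g\in C_c^\infty$ such that $h:=Ug\in\Sch$ has no zeros in $|x|\leq R_0$. By radial symmetry, the set
\begin{align*}
\{-u(x,t_*)/h(x):|x|\leq R_0\}\subset\mathbb{C}
\end{align*}
is a smooth image of a segment, so it has zero area. For a sufficiently small $z$ outside this set, $u(t_*)+zh$ has no zeros in $\R^n$. Replace $u(0)$ by $u(0)+zg$ and keep $V$. The new data are compactly supported and lie in $\Sigma^k$. By Lemma \ref{lm:tame}, the expansion of $u$ on $[t_*,1]$ is unchanged. That expansion and continuity on compact sets show that $u$ has no zeros on $\R^n\times[t_*,t_*+\varepsilon]$ for some $0<\varepsilon<1-t_*$.

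On $[t_*,1]$, replace $(u,V)$ by the pair given in Proposition \ref{pr:rest}. The bound \eqref{eq:total} still holds. For $t$ near $1$, both functions are now real and independent of $t$, and $u>0$. Hence
\begin{align*}
u(x,t):=\overline{u(x,2-t)},\qquad V(x,t):=V(x,2-t),\qquad1\leq t\leq2,
\end{align*}
extends $V$ smoothly and extends $u$ as a solution of \eqref{eq:S}. Finally, $u(2)=\overline{u(0)}$ is compactly supported and $2M_\infty(V)\leq138\sqrt k$.
\end{proof}

\section{Optimality of the solution and some extensions}\label{sec:uniqueness}

We now prove that a potential of size $\sqrt k$ is necessary. In this section $V$ is any bounded complex potential and $u$ is a non-zero solution, so that $u(t)\neq0$ for every $t$. We use the logarithmic convexity method of \cite{AN}, in the form developed by \cite{EKPV08}. The new step is Proposition \ref{pr:persist}, which takes the place of \eqref{eq:EKPV}.

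Call a smooth real weight $\varphi$ \emph{admissible} on $I=[t_0,t_1]$ in either of these cases:
\begin{itemize}
\item[(a)] $\varphi=\varphi(x)$ has bounded derivatives of every positive order, and $e^\varphi u\in C(I;L^2)$;
\item[(b)] $\varphi=|x|^2+B(t)\,\xi\cdot x$ with $\xi\in\R^n$, and $e^{\mu|x|^2}u\in L^\infty(I;L^2)$ for some $\mu>1$.
\end{itemize}
Let $\rho_\varepsilon\geq0$ be a standard mollifier in $x$, supported in $|x|\leq\varepsilon$, and set
\begin{align*}
f:=e^\varphi(\rho_\varepsilon*u),\qquad g:=-ie^\varphi\big(\rho_\varepsilon*(Vu)\big).
\end{align*}
Then $\partial_tf=Sf+Af+g$, where $S:=\partial_t\varphi-i(2\nabla\varphi\cdot\nabla+\Delta\varphi)$ is symmetric and $A:=i(\Delta+|\nabla\varphi|^2)$ is skew-symmetric. For every $m$, $g$ is bounded and $f$ is Lipschitz in time, with values in $H^m$ in case (a) and in $\Sigma^m$ in case (b). This justifies the computations below. In both cases, as $\varepsilon\to0$,
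\begin{align}\label{eq:moll}
f\to e^\varphi u\quad\text{and}\quad e^\varphi(\rho_\varepsilon*|u|)\to e^\varphi|u|\quad\text{in }C(I;L^2).
\end{align}
In particular, $\|f\|$ is bounded away from zero when $\varepsilon$ is small.

\begin{lemma}\label{lm:freq}
Let $\varphi$ be admissible. Put $N:=\jp{Sf,f}/\|f\|^2$, $Z:=\|(S-N)f\|/\|f\|$, and
\begin{align*}
Q:=\int\Big(4D^2\varphi(\nabla f,\nabla\overline f)+4\nabla\partial_t\varphi\cdot\Im(\overline f\nabla f)+\big(\partial_t^2\varphi+4D^2\varphi(\nabla\varphi,\nabla\varphi)-\Delta^2\varphi\big)|f|^2\Big)\rmd x.
\end{align*}
Then, for almost every $t$,
\begin{align}\label{eq:freq}
\big|(\log\|f\|)'-N\big|\leq\frac{\|g\|}{\|f\|},\qquad N'\geq\frac{Q}{\|f\|^2}+2Z^2-2Z\frac{\|g\|}{\|f\|}.
\end{align}
Suppose, in addition, that $Q\geq P''(t)\|f\|^2$ for all small $\varepsilon$, where $P$ is smooth and $P(t_0)=P(t_1)=0$. Then
\begin{align}\label{eq:convex}
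\|e^\varphi u(t)\|\leq Ce^{P(t)}\max_{j=0,1}\|e^\varphi u(t_j)\|,\qquad t\in I,
\end{align}
where $C$ depends only on $|I|\,\|V\|_\infty$.
\end{lemma}

\begin{proof}
Expanding the commutator gives $Q=\jp{(\partial_tS+[S,A])f,f}$. Differentiation then yields
\begin{align*}
(\log\|f\|)'=N+\frac{\Re\jp{g,f}}{\|f\|^2},\qquad N'=\frac{Q+2\|(S-N)f\|^2+2\Re\jp{g,(S-N)f}}{\|f\|^2},
\end{align*}
which implies \eqref{eq:freq}.

Let $M:=\|V\|_\infty$. By \eqref{eq:moll}, $\|g\|\leq2M\|f\|$ for small $\varepsilon$, and so $N'\geq P''-2M^2$. Thus $\int_{t_0}^tN-P(t)-M^2(t-t_0)(t_1-t)$ is convex and attains its maximum at an endpoint. Moreover, $\int_{t_0}^tN$ differs from $\log(\|f(t)\|/\|f(t_0)\|)$ by at most $2M|I|$. Letting $\varepsilon\to0$ gives \eqref{eq:convex}.
\end{proof}

We cannot yet use a linear weight, because it need not be admissible: the solution in Theorem \ref{th:counter} decays only like $|x|^{-p}$ at time $T/2$. We therefore bend $e^{\lambda x_1}$ into a power of $x_1$. Convexity is lost, but $N$ still satisfies a Riccati inequality.

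\begin{proposition}[Persistence of exponential decay]\label{pr:persist}\ \\
Assume \eqref{eq:H} and $TM_\infty(V)<\pi\sqrt{2k-1}$. Suppose that $u\in L^\infty([0,T];H^k)$ or $\jp{x}^ku\in L^\infty([0,T];L^2)$. Then $e^{\lambda|x|}u\in C([0,T];L^2)$ for all $\lambda>0$.
\end{proposition}

\begin{proof}
We first recall why the first alternative implies the second. For $0<\varepsilon<1$, the weight $w:=\jp{x}/\jp{\varepsilon x}$ is bounded and satisfies $w\geq1$ and $|\nabla w|\leq2$. Let $X_j:=\|w^{k-j}\nabla^ju\|$. Integration by parts gives $X_j^2\leq CX_{j-1}(X_j+X_{j+1})$ for $1\leq j<k$. By Young's inequality and induction on $j$, we get $X_j\leq\theta X_{j+1}+C_\theta X_0$ for every $\theta>0$. Hence $X_1\leq C(X_0+X_k)$. The equation gives $(X_0^2)'\leq CX_0(X_0+X_1)$. No constant depends on $\varepsilon$, so Gronwall's inequality and $\varepsilon\to0$ show that $\jp{x}^ku\in L^\infty([0,T];L^2)$.

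Choose $r\in(1/2,k)$ and constants $M_1$, $M_2$, $\omega$ such that
\begin{align*}
M_\infty(V)<M_1<M_2<\omega\sqrt{2r-1},\qquad\omega T<\pi.
\end{align*}
By interpolation, $\jp{x}^ru\in C([0,T];L^2)$. Fix $\lambda>0$. For $0<\delta\leq1$, define
\begin{align*}
h(z):=\Big(1-\frac z\lambda\Big)\frac{\delta z^2}{r\delta+z^2},\qquad0\leq z\leq\lambda.
\end{align*}
Then $0\leq h\leq\min\{\delta,z^2/r\}$, and $h'$ and $h''$ are bounded uniformly in $\delta$. Let $\psi$ solve $\psi'=-h(\psi)$ on $\R$ with $\psi(0)=\lambda/2$. It decreases from $\lambda$ to $0$. Its convergence at $-\infty$ is exponential, since $h'(\lambda)<0$. We may thus set
\begin{align*}
\varphi_a(x_1):=\lambda x_1-\int_{-\infty}^{x_1-a}(\lambda-\psi(z))\,\rmd z,\qquad a>0.
\end{align*}
We have $\varphi_a\uparrow\lambda x_1$ as $a\to\infty$. As $z\to0$, $1/h(z)=r/z^2+O(1/z)$. Using $\psi$ as the variable of integration, we find that $x_1\psi(x_1-a)\to r$ and $\varphi_a=-r\log\psi(x_1-a)+O(1)$ as $x_1\to\infty$. Therefore $e^{\varphi_a}\leq C_a\jp{x}^r$, and $\varphi=\varphi_a$ is admissible. It satisfies
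\begin{align*}
0<\varphi'<\lambda,\qquad\varphi''\geq-(\varphi')^2/r,\qquad|\varphi''|+|\varphi'''|+|\varphi''''|\leq C\delta,
\end{align*}
where $C$ depends only on $\lambda$ and $r$. For this weight,
\begin{align*}
Q&=\int\Big(4\varphi''|\partial_1f|^2+\big(4\varphi''(\varphi')^2-\varphi''''\big)|f|^2\Big)\rmd x,\\
\|Sf\|^2&=\int\Big(4(\varphi')^2|\partial_1f|^2+\big((\varphi'')^2-2(\varphi'\varphi'')'\big)|f|^2\Big)\rmd x.
\end{align*}
Hence $Q\geq-\|Sf\|^2/r-C\delta\|f\|^2$. Also, $\|Sf\|^2=(Z^2+N^2)\|f\|^2$. At times when $\|g\|\leq M_2\|f\|$, \eqref{eq:freq} therefore gives
\begin{align}\label{eq:riccati}
N'\geq\Big(2-\frac1r\Big)Z^2-2M_2Z-\frac{N^2}r-C\delta\geq-\frac{N^2}r-\frac{rM_2^2}{2r-1}-C\delta\geq-\frac{N^2}r-r\omega^2.
\end{align}
For the last inequality we fix $\delta$ small enough, independently of $a$.

Since $|V|\leq M_1$ outside a ball and $\varphi_a\leq\lambda x_1$, we have $\|e^{\varphi_a}Vu\|\leq M_1\|e^{\varphi_a}u\|+C_1$ with $C_1$ independent of $a$. Take $\Lambda$ larger than $\|e^{\lambda x_1}u(0)\|$ and $\|e^{\lambda x_1}u(T)\|$, and such that $M_1+C_1/\Lambda<M_2$.

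Suppose that $\|e^{\varphi_a}u(t_*)\|>\Lambda$. Let $(t_0,t_1)$ be the largest interval around $t_*$ on which this inequality holds. The norm equals $\Lambda$ at both endpoints. As $\varphi_a$ is $\lambda$-Lipschitz, $\|g\|\leq e^{\lambda\varepsilon}\|e^{\varphi_a}Vu\|$. Together with \eqref{eq:moll}, this gives $\|g\|\leq M_2\|f\|$ on $[t_0,t_1]$ for small $\varepsilon$. By \eqref{eq:riccati}, the angle $\Theta:=\arctan(N/(r\omega))$ satisfies $\Theta'\geq-\omega$ there.

It follows that either $\Theta\leq\omega T/2$ throughout $[t_0,t_*]$, or $\Theta\geq-\omega T/2$ throughout $[t_*,t_1]$. Integrate the first inequality of \eqref{eq:freq} over the corresponding interval and let $\varepsilon\to0$. In both cases,
\begin{align*}
\|e^{\varphi_a}u(t_*)\|\leq\Lambda\exp\big(TM_2+Tr\omega\tan(\omega T/2)\big).
\end{align*}
This bound thus holds at every time and does not depend on $a$. Letting $a\to\infty$ gives $\sup_t\|e^{\lambda x_1}u(t)\|<\infty$. The same argument applies to each $\pm x_j$ and every $\lambda$, so $\sup_t\|e^{\lambda|x|}u(t)\|<\infty$ for every $\lambda$. Continuity follows by interpolation.
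\end{proof}

We still have to pass from exponential decay to the sharp Gaussian constant. The theorem of \cite{EKPV10} is stated under their conditions on $V$, so we give a proof. It uses the weights of \cite{EKPV08}, followed by a comparison argument in place of the iteration in \cite{EKPV10}. Define the \emph{width}
\begin{align*}
\sigma(t):=\inf\big\{a>0:e^{|x|^2/a^2}u(t)\in L^2\big\}\in[0,\infty].
\end{align*}

\begin{proposition}[An inequality for the width]\label{pr:width}\ \\
Suppose that $e^{\lambda|x|}u\in C([0,T];L^2)$ for all $\lambda>0$. Let $0\leq t_0<t<t_1\leq T$, and let $\ell$ be affine and positive on $[t_0,t_1]$ with $\ell(t_j)\geq\sigma(t_j)$ for $j=0,1$. Then
\begin{align}\label{eq:width}
0\leq\sigma(t)^2\leq\ell(t)^2-\frac{16(t-t_0)(t_1-t)}{\ell(t_0)\ell(t_1)}.
\end{align}
\end{proposition}

\begin{proof}
By a limiting argument we may assume that $\ell(t_j)>\sigma(t_j)$. Apply Proposition \ref{pr:change}(i). The function $v$ is a non-zero solution on an interval $[s_0,s_1]$, with a bounded potential. It has the same exponential integrability as $u$, and $e^{\mu|y|^2}v(s_j)\in L^2$ for some $\mu>1$.

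The weight $\xi\cdot y$ is admissible for $v$ and has $Q=0$. Hence \eqref{eq:convex} gives
\begin{align*}
\|e^{\xi\cdot y}v(s)\|^2\leq C\big(\|e^{\xi\cdot y}v(s_0)\|^2+\|e^{\xi\cdot y}v(s_1)\|^2\big),
\end{align*}
with $C$ independent of $\xi$. Integrating by means of
\begin{align}\label{eq:gauss}
\int e^{2\xi\cdot y-|\xi|^2/(2\mu)}\,\rmd\xi=(2\pi\mu)^{n/2}e^{2\mu|y|^2},
\end{align}
we obtain $e^{\mu|y|^2}v\in L^\infty([s_0,s_1];L^2)$.

The weight $\varphi=|y|^2+B(s)\,\xi\cdot y$, with $B:=(s-s_0)(s_1-s)/2$, is therefore admissible. Since $B''=-1$, completing squares gives
\begin{align*}
Q&=\int\Big(8|\nabla f|^2+4B'\xi\cdot\Im(\overline f\nabla f)+\big(B''\xi\cdot y+8|2y+B\xi|^2\big)|f|^2\Big)\rmd y\\
&\geq-\Big(\frac{(B')^2+BB''}{2}+\frac1{128}\Big)|\xi|^2\|f\|^2=P''\|f\|^2,\qquad P:=\Big(\frac B{128}-\frac{B^2}4\Big)|\xi|^2.
\end{align*}
Use \eqref{eq:convex} at $s=s(t)$ and rename $B(s)\xi$ as $\xi$. We get
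\begin{align*}
\big\|e^{|y|^2+\xi\cdot y}v(s)\big\|\leq Ce^{E|\xi|^2}\quad\text{for all }\xi\in\R^n,\qquad E:=\frac{1-32B(s)}{128B(s)}.
\end{align*}
If $E<0$, letting $|\xi|\to\infty$ shows that $v(s)$ vanishes on every ball, which is impossible. So $E\geq0$. By \eqref{eq:gauss}, $e^{(1+\mu')|y|^2}v(s)\in L^2$ whenever $\mu'>0$ and $4E\mu'<1$. This means that $\sigma(t)^2/\ell(t)^2\leq1-32B(s)$. Finally, Proposition \ref{pr:change}(i) gives
\begin{align*}
32B(s)=\frac{16(t-t_0)(t_1-t)}{\ell(t_0)\ell(t_1)\ell(t)^2},
\end{align*}
and \eqref{eq:width} follows.
\end{proof}

\begin{theorem}\label{th:hardy}
Let $n,k\geq1$, and let $V$ be a bounded complex potential on $\R^n\times[0,T]$ with
\begin{align*}
TM_\infty(V)<\pi\sqrt{2k-1}.
\end{align*}
Let $u$ solve \eqref{eq:S}, with $u\in L^\infty([0,T];H^k)$ or $\jp{x}^ku\in L^\infty([0,T];L^2)$. If \eqref{eq:H} holds, then $u\equiv0$.
\end{theorem}

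\begin{proof}
Suppose that $u\not\equiv0$. By Propositions \ref{pr:persist} and \ref{pr:width}, $\sigma$ is finite and convex on $[0,T]$, and hence upper semicontinuous. After increasing $\alpha$ and $\beta$ slightly, we have $\sigma(0)<\alpha$, $\sigma(T)<\beta$, and still $\alpha\beta<4T$. Let $\ell_0:=\alpha(1-t/T)$, $\ell_1:=\beta t/T$, and
\begin{align*}
G_c:=\big(\ell_0^2+\ell_1^2+2c\,\ell_0\ell_1\big)^{1/2},\qquad-1\leq c\leq1.
\end{align*}
These functions increase with $c$ and take the values $\alpha$ and $\beta$ at the endpoints. For $c>-1$ they are positive and satisfy
\begin{align}\label{eq:ermakov}
G_c^3G_c''=(1-c^2)\alpha^2\beta^2/T^2<16.
\end{align}
Convexity gives $\sigma\leq G_1$. Let $c$ be the least number in $[-1,1]$ for which $\sigma\leq G_c$ on $[0,T]$.

Assume that $c>-1$. By minimality and upper semicontinuity, $\sigma(t_*)=G_c(t_*)$ at some $t_*$, which must lie in $(0,T)$. Apply \eqref{eq:width} on $[t_*-h,t_*+h]$, with $\ell$ equal to $G_c$ at both endpoints. As $h\to0$,
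\begin{align*}
G_c(t_*)^2\leq G_c(t_*)^2+h^2\Big(G_c(t_*)G_c''(t_*)-\frac{16}{G_c(t_*)^2}\Big)+o(h^2),
\end{align*}
which contradicts \eqref{eq:ermakov}.

Hence $c=-1$ and $\sigma\leq|\ell_0-\ell_1|$, so $\sigma(t_0)=0$ at some $t_0\in(0,T)$. Now apply \eqref{eq:width} on $[t_0,T]$ with $\ell(T)=\beta$, and let $\ell(t_0)\downarrow0$. The right-hand side tends to $-\infty$, a contradiction.
\end{proof}

We end with three remarks on the scope of the two theorems.

\begin{remark}[The critical size of the potential]
Let $\mathfrak m(n,k)$ be the infimum of $TM_\infty(V)$ over the bounded potentials that admit a non-zero solution in $L^\infty([0,T];H^k)$ satisfying \eqref{eq:H}. Theorems \ref{th:counter} and \ref{th:hardy} give
\begin{align*}
\pi\sqrt{2k-1}\leq\mathfrak m(n,k)\leq140\sqrt k\qquad\text{for all }n,k\geq1.
\end{align*}
The same bounds hold if the potentials are required to be real and smooth, or if \eqref{eq:H} is replaced by compact support at both times.
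\end{remark}

\begin{remark}[Smooth solutions]
If $u\in L^\infty([0,T];H^k)$ for every $k$, then Theorem \ref{th:hardy} applies to any bounded potential. For such solutions, boundedness of $V$ is enough for the sharp principle. By Theorem \ref{th:counter}, no fixed finite $k$ has this property.
\end{remark}

\begin{remark}[The endpoint with a real potential]
\cite{EKPV10} showed with a complex potential that uniqueness can fail when $\alpha\beta=4T$. A variant of their example has a real potential. Take $\ell=\sqrt{1+t^2}$ on $[-1,1]$, so that $\ell^3\ell''=1$, and set
\begin{align*}
v:=e^{ins/2}e^{-|y|^2/4}\jp{y}^{-n},\qquad W:=\jp{y}^n\Delta\jp{y}^{-n}-n\jp{y}^{-2}.
\end{align*}
Then $i\partial_sv+\Delta v-\frac14|y|^2v=Wv$. Proposition \ref{pr:change} gives a Schwartz solution of \eqref{eq:S} with a real potential $V=O(\jp{x}^{-2})$ and $e^{|x|^2/8}u(\pm1)\in L^2$. Here $\alpha\beta=8=4T$, so the inequality in \eqref{eq:H} has to be strict in Theorem \ref{th:hardy}, even for real potentials.
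\end{remark}

\section{Conclusions}\label{sec:conclusions}

Boundedness of the potential does not imply Hardy's uncertainty principle for the Schr\"odinger equation. It does not even exclude compact support at two times. A singularity of the data emits a polynomial tail, and a real bounded potential can stop that tail and send it back exactly. A time-space change of the form used by \cite{ADG} reduces each step of this process to a system of two ordinary differential equations at every order of the expansion.

Smoother solutions have thinner tails, which are harder to turn around. For $H^k$ solutions the least size of the potential at infinity is of order $\sqrt k/T$, uniformly in the dimension. We have not determined the exact value of $\mathfrak m(n,k)$. Our potentials also depend on time and oscillate ever faster as $|x|\to\infty$. The construction therefore says nothing about rough solutions when the potential has bounded derivatives, or when it is complex and independent of time.

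\begin{thebibliography}{99}

\bibitem[Agmon and Nirenberg(1967)]{AN}
Agmon, S. and Nirenberg, L. (1967). Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space. \emph{Comm. Pure Appl. Math.}, 20:207--229.

\bibitem[Azze et al.(2021)]{ADG}
Azze, A., D'Auria, B., and Garc\'ia-Portugu\'es, E. (2021). Optimal stopping of an Ornstein--Uhlenbeck bridge. arXiv:2110.13056.

\bibitem[Barcel\'o et al.(2013)]{BFGRV}
Barcel\'o, J. A., Fanelli, L., Guti\'errez, S., Ruiz, A., and Vilela, M. C. (2013). Hardy uncertainty principle and unique continuation properties of covariant Schr\"odinger flows. \emph{J. Funct. Anal.}, 264:2386--2415.

\bibitem[Cassano and Fanelli(2015)]{CF}
Cassano, B. and Fanelli, L. (2015). Sharp Hardy uncertainty principle and Gaussian profiles of covariant Schr\"odinger evolutions. \emph{Trans. Amer. Math. Soc.}, 367:2213--2233.

\bibitem[Escauriaza et al.(2006)]{EKPV06}
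Escauriaza, L., Kenig, C. E., Ponce, G., and Vega, L. (2006). On uniqueness properties of solutions of Schr\"odinger equations. \emph{Comm. Partial Differential Equations}, 31:1811--1823.

\bibitem[Escauriaza et al.(2008)]{EKPV08}
Escauriaza, L., Kenig, C. E., Ponce, G., and Vega, L. (2008). Hardy's uncertainty principle, convexity and Schr\"odinger evolutions. \emph{J. Eur. Math. Soc.}, 10:883--907.

\bibitem[Escauriaza et al.(2010)]{EKPV10}
Escauriaza, L., Kenig, C. E., Ponce, G., and Vega, L. (2010). The sharp Hardy uncertainty principle for Schr\"odinger evolutions. \emph{Duke Math. J.}, 155:163--187.

\bibitem[Escauriaza et al.(2012)]{EKPV12}
Escauriaza, L., Kenig, C. E., Ponce, G., and Vega, L. (2012). Uniqueness properties of solutions to Schr\"odinger equations. \emph{Bull. Amer. Math. Soc.}, 49:415--442.

\bibitem[Escauriaza et al.(2016)]{EKPV16}
Escauriaza, L., Kenig, C. E., Ponce, G., and Vega, L. (2016). Hardy uncertainty principle, convexity and parabolic evolutions. \emph{Comm. Math. Phys.}, 346:667--678.

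\bibitem[Fern\'andez-Bertolin and Malinnikova(2021)]{FBM}
Fern\'andez-Bertolin, A. and Malinnikova, E. (2021). Dynamical versions of Hardy's uncertainty principle: a survey. \emph{Bull. Amer. Math. Soc.}, 58:357--375.

\bibitem[Fern\'andez-Bertolin and Vega(2017)]{FBV}
Fern\'andez-Bertolin, A. and Vega, L. (2017). Uniqueness properties for discrete equations and Carleman estimates. \emph{J. Funct. Anal.}, 272:4853--4869.

\bibitem[Hardy(1933)]{Hardy}
Hardy, G. H. (1933). A theorem concerning Fourier transforms. \emph{J. London Math. Soc.}, 8:227--231.

\bibitem[Ionescu and Kenig(2004)]{IK}
Ionescu, A. D. and Kenig, C. E. (2004). $L^p$ Carleman inequalities and uniqueness of solutions of nonlinear Schr\"odinger equations. \emph{Acta Math.}, 193:193--239.

\bibitem[Jaming et al.(2018)]{JLMP}
Jaming, P., Lyubarskii, Y., Malinnikova, E., and Perfekt, K.-M. (2018). Uniqueness for discrete Schr\"odinger evolutions. \emph{Rev. Mat. Iberoam.}, 34:949--966.

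\bibitem[Kenig et al.(2003)]{KPV}
Kenig, C. E., Ponce, G., and Vega, L. (2003). On unique continuation for nonlinear Schr\"odinger equations. \emph{Comm. Pure Appl. Math.}, 56:1247--1262.

\bibitem[Masuda and Nakamura(2008)]{MN}
Masuda, S. and Nakamura, K. (2008). Fast-forward problem in quantum mechanics. \emph{Phys. Rev. A}, 78:062108.

\bibitem[Meshkov(1992)]{Meshkov}
Meshkov, V. Z. (1992). On the possible rate of decay at infinity of solutions of second order partial differential equations. \emph{Math. USSR-Sb.}, 72:343--361.

\bibitem[Niederer(1973)]{Niederer}
Niederer, U. (1973). The maximal kinematical invariance group of the harmonic oscillator. \emph{Helv. Phys. Acta}, 46:191--200.

\bibitem[Shepp(1969)]{Shepp}
Shepp, L. A. (1969). Explicit solutions to some problems of optimal stopping. \emph{Ann. Math. Statist.}, 40:993--1010.

\end{thebibliography}

\end{document}
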